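# Two short proofs on linearity defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive Şega's characterization of linearity defect by maps of Tor from one short exact sequence. We then give a short trace argument showing that a Noetherian local ring whose residue field has finite linearity defect is Koszul. This replaces the separate arguments known for short rings, complete intersections and Golod rings, and answers the question of Herzog and Iyengar in general.

## 1. Introduction

Let $(R,\mathfrak m,k)$ be a commutative Noetherian local ring. Put $\mathfrak m^n=R$ for $n\le0$, and let $G=\bigoplus_n G_n$ with $G_n=\mathfrak m^n/\mathfrak m^{n+1}$. Let $(F,\partial)$ be the minimal free resolution of a finitely generated module $M$, and put $T=F/\mathfrak mF$. The *linear part* of $F$ is the complex $L=G\otimes_kT$ with

$$L^n_i=\mathfrak m^nF_i/\mathfrak m^{n+1}F_i=G_n\otimes_kT_i,\qquad d\colon L^n_i\to L^{n+1}_{i-1}\ \text{ induced by }\partial .$$

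We write $H^n_i(L)$ for its homology at $L^n_i$, and $H_i(L)=\bigoplus_nH^n_i(L)$. The *linearity defect* of Herzog and Iyengar [HI] is

$$\operatorname{ld}_RM=\sup\{i: H_i(L)\ne0\},\qquad \operatorname{ld}_R0=0.$$

The ring $R$ is *Koszul* if $\operatorname{ld}_Rk=0$. Equivalently, $G$ is a Koszul algebra [HI].

The main theorem of Şega's paper concerns the natural maps

$$\nu^n_i\colon \operatorname{Tor}^R_i(M,R/\mathfrak m^{n+1})\to\operatorname{Tor}^R_i(M,R/\mathfrak m^n).$$

**Theorem A** (Şega [S, Theorem 2.2]).

- (a) For $i>0$, one has $H_i(L)=0$ if and only if $\nu^n_{i+1}=0=\nu^n_i$ for all $n>0$.
- (b) For $r\ge0$, one has $\operatorname{ld}_RM\le r$ if and only if $\nu^n_i=0$ for all $i>r$ and $n\ge0$.
- (c) One has $\operatorname{ld}_RM=0$ if and only if $\nu^n_i=0$ for all $i>0$ and $n\ge0$.

She used it to study the question [HI, 1.14] of whether $\operatorname{ld}_Rk<\infty$ forces $R$ to be Koszul. We show that it always does.

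**Theorem B.** For every commutative Noetherian local ring $R$, if $\operatorname{ld}_Rk<\infty$, then $\operatorname{ld}_Rk=0$.

### Previous results

The only earlier proof of Theorem A in this generality that I know is Şega's. It reduces to complete rings by flat base change and translates the vanishing of $\nu$ into conditions on elements. It then makes three separate element chases, including an induction and the summation of an infinite series.

The known cases of Theorem B include:

- standard graded algebras [HI], using the theorem of Avramov and Peeva [AP];
- rings with $\mathfrak m^3=0$ [S], and then $\mathfrak m^4=0$ [AM];
- complete intersections and Golod rings with $G$ Cohen–Macaulay [S], and then all complete intersections and all Cohen–Macaulay Golod rings [My];
- rings for which $k$ has the same Betti numbers over $R$ and over $G$ [AR];
- in residue characteristic zero, rings with $\mathfrak m^2$ principal and Cohen–Macaulay rings of almost minimal multiplicity [KN].

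Kien and Nguyen [KN] record the general question as open in 2025, and I know of no later solution.

### What is new

Section 2 obtains both directions of Theorem A from one short exact sequence, which also describes $H(L)$ when it does not vanish. The proof needs no completion, base change or successive approximation. It uses only the long exact homology sequence and the Artin–Rees lemma.

Section 3 proves Theorem B, independently of Section 2, by one argument for all rings and all characteristics. It uses no reduction to the Artinian case, no Golod or small homomorphisms, and no Tate resolutions. It also does not use the Avramov–Peeva theorem. Section 4 recovers the multiplicity statements of [S, Theorems 6.5 and 7.2].

No result of [S] is used. We do not treat the refined Questions 2 and 3 of [S], which concern one value of $n$ at a time.

The computation in Section 2 is an instance of Massey's derived couple [Ma]. Section 3 adapts the idea of the Becker–Gottlieb transfer [BG]: the trace of the identity is the Euler characteristic, and this gives a splitting when it is a unit. The Hopf algebra structure we use is classical and goes back to Assmus and Levin; see [GL]. The product on $L$, and the fact that $G_{>0}$ annihilates $H(L)$, were used in [AM].

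## 2. Proof of Theorem A

Put
$$A^n_i=H_i(F/\mathfrak m^nF)=\operatorname{Tor}_i^R(M,R/\mathfrak m^n),\qquad V^n_i=\operatorname{im}\nu^n_i\subseteq A^n_i.$$
For each $i$, the maps $\nu$ give a tower
$$V_i\colon\qquad \cdots\to V_i^2\to V_i^1\to V_i^0=0.$$

By minimality, the complex $\mathfrak m^nF/\mathfrak m^{n+1}F$ has zero differential. Its inclusion in $F/\mathfrak m^{n+1}F$ therefore gives a long exact sequence

$$A^{n+1}_{i+1}\xrightarrow{\ \nu\ }A^n_{i+1}\xrightarrow{\ \beta\ }L^n_i\xrightarrow{\ \alpha\ }A^{n+1}_i\xrightarrow{\ \nu\ }A^n_i .$$

The connecting map $\beta$ is induced by $\partial$, so $d=\beta\alpha$. Hence
$$\operatorname{im}d\ \subseteq\ \operatorname{im}\beta=\ker\alpha\ \subseteq\ \ker d.$$
Exactness identifies the two successive quotients. Omitting indices,

$$\frac{\operatorname{im}\beta}{\operatorname{im}d}\cong\frac{A}{\operatorname{im}\alpha+\ker\beta}=\frac A{\ker\nu+\operatorname{im}\nu}\cong\frac V{\nu V},$$

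$$\frac{\ker d}{\ker\alpha}\cong\operatorname{im}\alpha\cap\ker\beta=\ker\nu\cap V.$$

With indices restored, this is the short exact sequence

$$0\to\operatorname{coker}\bigl(V^n_{i+1}\to V^{n-1}_{i+1}\bigr)\to H^n_i(L)\to\ker\bigl(V^{n+1}_i\to V^n_i\bigr)\to0. \tag{1}$$

So if the towers $V_{i+1}$ and $V_i$ vanish, then $H_i(L)=0$.

Conversely, suppose $H_i(L)=0$. By (1), all maps in $V_i$ are injective. Since $V_i^0=0$, we get $V_i=0$.

Also by (1), all maps in $V_{i+1}$ are surjective. Thus $V^n_{i+1}$ lies in the image of $A^p_{i+1}\to A^n_{i+1}$ for every $p>n$. This map is zero for large $p$. Indeed, the Artin–Rees lemma gives $\partial F_{i+1}\cap\mathfrak m^pF_i\subseteq\mathfrak m^n\partial F_{i+1}$, so every $x\in F_{i+1}$ with $\partial x\in\mathfrak m^pF_i$ lies in
$$\mathfrak m^nF_{i+1}+\ker\partial=\mathfrak m^nF_{i+1}+\partial F_{i+2}.$$
Hence $V_{i+1}=0$.

This proves (a). Applying (a) to all $i>r$ gives (b), and (c) is the case $r=0$. $\square$

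## 3. Proof of Theorem B

Now let $M=k$, with $F_0=R$ and augmentation $\varepsilon\colon F\to k$. The Yoneda algebra $E=\operatorname{Ext}_R(k,k)$ acts on $L$, and we will see that the only equivariant endomorphisms of $L$ are scalars. When $\operatorname{ld}_Rk<\infty$, a trace produces such an endomorphism that fixes $1$ and kills $H_{>0}(L)$.

Signs always refer to the homological (lower) degree, written $|\cdot|$. Elements of $E^j$ have degree $-j$.

### 3.1. The standard structure on $L$

We recall the classical construction in the form we need. A chain map $\varphi$ of any degree satisfies $\partial\varphi=(-1)^{|\varphi|}\varphi\partial$. The map
$$\operatorname{Hom}_R(F^{\otimes r},F)\to\operatorname{Hom}_R(F^{\otimes r},k),\qquad\varphi\mapsto\varepsilon\varphi,$$
is a quasi-isomorphism, and its target has zero differential. So a chain map $\varphi\colon F^{\otimes r}\to F$ is determined up to homotopy by $\varepsilon\varphi$, which can be prescribed arbitrarily. By minimality, homotopic maps agree modulo $\mathfrak m$.

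For $r=1$, the homotopy classes form the algebra $E$. Thus $E$ acts on $T$, and

$$\text{the pairing } E^i\times T_i\to T_0=k \text{ is perfect.} \tag{2}$$

Choose a chain map $\mu\colon F\otimes_RF\to F$ with $\varepsilon\mu=\varepsilon\otimes\varepsilon$. By the uniqueness above, $\mu$ is unital, associative and graded-commutative up to homotopy. Hence it makes $T$ a graded-commutative algebra.

Composition with the iterated product identifies $E^{\otimes r}$ with the homotopy classes of chain maps $F^{\otimes r}\to F$, as one sees by applying $\varepsilon$. So each $\theta\in E$ determines a unique element
$$\Delta\theta=\sum\theta'\otimes\theta''\in E\otimes_kE\qquad\text{with}\qquad\theta\circ\mu\simeq\mu\circ\Delta\theta.$$
Uniqueness shows that $\Delta$ is an algebra map. It also turns the three properties of $\mu$ into the counit law, coassociativity and graded cocommutativity of $\Delta$. Thus $E$ is a connected graded bialgebra, and so it has an antipode $S$. We write $\epsilon\colon E\to E^0=k$ for the counit.

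A chain map of minimal complexes induces a chain map of their linear parts, namely $\mathrm{id}_G$ tensored with its reduction modulo $\mathfrak m$. Applying this to $\theta$ and $\mu$ gives the following rules in the algebra $L=G\otimes_kT$:

$$\begin{gathered}
d(\theta a)=(-1)^{|\theta|}\theta\,da,\qquad d(ab)=(da)b+(-1)^{|a|}a\,db,\\
\theta(ab)=\sum(-1)^{|\theta''||a|}(\theta'a)(\theta''b).
\end{gathered}\tag{3}$$

Finally, $dT_1=G_1$, because $\partial F_1=\mathfrak m$.

By an *$E$-complex* we mean a bigraded vector space $X=\bigoplus X^n_i$ with an $E$-action such that $E^jX^n_i\subseteq X^n_{i-j}$, and a differential $d\colon X^n_i\to X^{n+1}_{i-1}$ such that $d\theta=(-1)^{|\theta|}\theta d$. *Morphisms* preserve both indices and commute with $d$ and $E$. Thus $L$ is an $E$-complex, and $k=L^0_0$ is an $E$-subcomplex.

### 3.2. Two lemmas

**Lemma 1.**

- (a) Every morphism $L\to L$ is multiplication by a scalar.
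- (b) Let $X\subseteq Y$ be $E$-complexes with $Y/X$ exact and $Y^n=0$ for $n\ll0$. Then every morphism $X\to L$ extends to $Y$.

*Proof.* By (2), we have $L^n_i=\operatorname{Hom}_k(E^i,G_n)$. So for any graded $E$-module $N$, restriction to degree zero is a bijection

$$\{\text{degree-preserving $E$-linear maps }N\to L^n\}\longrightarrow\operatorname{Hom}_k(N_0,G_n).\tag{4}$$

Its inverse sends $\varphi$ to the map $y\mapsto(\theta\mapsto\varphi(\theta y))$, for $y\in N_i$ and $\theta\in E^i$. In particular, $L^n$ is an injective graded $E$-module.

(a) By (4), a morphism acts on $L^n$ as $\varphi_n\otimes\mathrm{id}_T$ for some linear map $\varphi_n\colon G_n\to G_n$. Commutation with $d$ on $G_n\otimes T_1$ says that $\varphi_{n+1}(gx)=\varphi_n(g)x$ for $g\in G_n$ and $x\in dT_1=G_1$. Since $G_1$ generates $G$, every $\varphi_n$ is multiplication by $\varphi_0(1)$.

(b) This is the usual extension argument for a complex of injectives. Suppose the morphism $f$ has been extended to $Y^j$ for all $j<n$, compatibly with $d$ in that range. On the submodule $X^n+dY^{n-1}$, define
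$$f(x+dy)=f(x)+df(y).$$
This is well defined: if $dy\in X$, then exactness of $Y/X$ gives $y=x'+dy'$ with $x'\in X$, so $df(y)=df(x')=f(dy)$. The map is $E$-linear, so it extends to $Y^n$ by injectivity of $L^n$. $\square$

**Lemma 2.** If $\operatorname{ld}_Rk<\infty$, then $L$ has a finite-dimensional $E$-subcomplex $D$ such that $L/D$ is exact and $\sum_i(-1)^i\dim_kD_i=1$.

*Proof.* For a cycle $z\in L$ and $t\in T_1$, we have $(dt)z=d(tz)$. So $G_1$ annihilates the finitely generated $G$-module $H_i(L)$, which is therefore finite-dimensional. By hypothesis, all of $H(L)$ is then finite-dimensional.

As a complex, $L$ is the direct sum of the finite-dimensional strands
$$L(p)=\bigoplus_{n+i=p}L^n_i,\qquad p\ge0.$$
Choose $q$ such that $L(p)$ is exact for all $p\ge q$, and put $D=\bigoplus_{p<q}L(p)$. Then $L/D$ is exact. Also $D$ is stable under $E$, since $E$ does not increase $n+i$.

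Filter $F$ by the subcomplexes $F(p)$ with $F(p)_i=\mathfrak m^{p-i}F_i$, so that $F(p)/F(p+1)=L(p)$. For every $p>q$, the complex $F(q)/F(p)$ is exact. A cycle of $F(q)_i$ therefore lies in
$$\bigcap_{p>q}\bigl(\partial F(q)_{i+1}+\mathfrak m^{p-i}F_i\bigr)=\partial F(q)_{i+1},$$
where the equality is Krull's intersection theorem.

Hence $F(q)$ is exact, and the finite-length complex $F/F(q)$ has homology $k$, in degree zero. Counting lengths gives
$$\sum_i(-1)^i\dim_kD_i=\sum_i(-1)^i\operatorname{length}\bigl(F/F(q)\bigr)_i=1.\qquad\square$$

### 3.3. The trace argument

Assume $\operatorname{ld}_Rk<\infty$, take $D$ from Lemma 2, and put
$$X=\operatorname{Hom}_k(D,D)\ \subseteq\ Y=\operatorname{Hom}_k(D,L).$$
Since $D$ is finite-dimensional, these are $E$-complexes with $Y^n=0$ for $n\ll0$. They carry the usual differential and Hopf algebra action:
$$u\mapsto d\circ u-(-1)^{|u|}u\circ d,\qquad \theta\cdot u=\sum(-1)^{|\theta''||u|}\,\theta'\circ u\circ S\theta''.$$
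The quotient $Y/X=\operatorname{Hom}_k(D,L/D)$ is exact, because $L/D$ is an exact complex of vector spaces.

We use two morphisms.

*Multiplication.* Define $\lambda\colon L\to Y$ by $\lambda(a)(b)=ab$. By (3) it commutes with the differentials. It is $E$-linear by (3) and the antipode identity:
$$(\theta\cdot\lambda(a))(b)=\sum(-1)^{(|\theta''|+|\theta'''|)|a|}(\theta'a)\bigl(\theta''S(\theta''')b\bigr)=(\theta a)b.$$

*Supertrace.* Define $\operatorname{str}\colon X\to k\subseteq L$ by $\operatorname{str}(u)=\operatorname{tr}(\sigma u)$, where $\sigma$ acts on $D_i$ as $(-1)^i$. It vanishes outside bidegree $(0,0)$. It also vanishes on graded commutators, hence on boundaries. It is $E$-linear by cocommutativity and the antipode identity:
$$\operatorname{str}(\theta\cdot u)=\operatorname{str}\Bigl(\sum(-1)^{|\theta'||\theta''|}S(\theta'')\,\theta'\circ u\Bigr)=\epsilon(\theta)\operatorname{str}(u).$$

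By Lemma 1(b), the supertrace extends to a morphism $\tau\colon Y\to L$. By Lemma 2,
$$\tau\lambda(1)=\operatorname{str}(\mathrm{id}_D)=1.$$
Lemma 1(a) now gives $\tau\lambda=\mathrm{id}_L$, so $\tau$ is surjective on homology.

Since $Y/X$ is exact, every homology class of $Y$ is represented by a cycle of $X$. But $\tau(X)\subseteq k\cdot1$. Hence $H(L)$ is spanned by the class of $1$, and $\operatorname{ld}_Rk=0$. $\square$

Both theorems also hold for standard graded algebras and graded modules, by localizing at the irrelevant ideal.

## 4. The multiplicity statements

Şega's theorems on complete intersections and Golod rings each include a third, numerical condition. We add it to recover their full statements. She assumes that $G$ is Cohen–Macaulay, which implies that $R$ is.

Write $s=\dim R$ and $c=\operatorname{edim}R-s$, and let $e(R)$ be the multiplicity.

**Corollary.** The equivalent conditions $\operatorname{ld}_Rk<\infty$ and $\operatorname{ld}_Rk=0$ are also equivalent to

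1. $e(R)=2^c$, if $R$ is a complete intersection;
2. $e(R)=c+1$, if $R$ is Cohen–Macaulay and Golod.

*Proof.* By Theorem B, it remains only to compare Koszulness with multiplicity, which is classical. Write the Hilbert series of $G$ as $h(t)/(1-t)^s$. Then $h(t)=1+ct+\cdots$ and $h(1)=e(R)$. Let $P(t)=\sum_i(\dim_kT_i)t^i$.

Suppose $R$ is Koszul. Euler characteristics of the strands of $L$ give
$$P(-t)h(t)=(1-t)^s.$$
In case 1, Tate's formula is $P(t)=(1+t)^s/(1-t)^c$ (see [GL]). So $h(t)=(1+t)^c$ and $e(R)=2^c$.

In case 2, the definition of a Golod ring gives
$$P(t)=\frac{(1+t)^{s+c}}{1-\sum_{j=1}^cb_jt^{j+1}},$$
where $b_j$ is the dimension of the $j$th Koszul homology of $R$. So $h(t)(1-t)^c$ has degree at most $c+1$. Hence $h(t)=1+ct$ and $e(R)=c+1$.

For the converses, we may assume that $R$ is complete and $k$ is infinite.

In case 2, Sally's theorem [Sa] says that a Cohen–Macaulay ring with $e(R)=c+1$ has $G$ Cohen–Macaulay. The quotient of $G$ by a maximal regular sequence of linear forms then has Hilbert series $1+ct$. That quotient is Koszul, and hence so is $G$.

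In case 1, write $R=Q/(f_1,\dots,f_c)$ with $(Q,\mathfrak n)$ regular and $f_j\in\mathfrak n^2$. Lift generators of a minimal reduction of $\mathfrak m$ to $x_1,\dots,x_s\in\mathfrak n$. In the regular ring $Q/(x)$, the ideal $(f)$ and the square of the maximal ideal both have multiplicity $2^c$.

Rees's theorem [Re] says that if two nested ideals primary to the maximal ideal of a regular local ring have equal multiplicity, then the smaller is a reduction of the larger. Therefore the classes of the $x_i$ in $\mathfrak n/\mathfrak n^2$ and of the $f_j$ in $\mathfrak n^2/\mathfrak n^3$ form a system of parameters of the polynomial ring $\operatorname{gr}Q$. They are thus a regular sequence. So $G$ is a complete intersection of quadrics, which is Koszul. $\square$
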